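\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\df}[1]{\emph{#1}}
\newcommand{\hy}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Simple arcs detect quasi-Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston showed that simple geodesics suffice to compare two hyperbolic
surfaces, and proposed using them to locate quasi-Fuchsian space among all
representations of a surface group. This paper gives an exact test, in
every genus, which uses only simple arcs. Fix a pants decomposition. A
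representation into $\PSL(2,\C)$ is quasi-Fuchsian if and only if the cuffs
are loxodromic and have invariant disks which nest along the six simple
arcs in each pair of pants. Neither discreteness nor faithfulness is
assumed, even for the pants groups.

The reason is topological. Three homeomorphisms of the sphere with product
the identity and with distinct fixed points, each conjugate to a
translation, always generate a free group which acts discontinuously on
an open set. The proof deforms their graphs as pseudoholomorphic curves.

The question of Bowditch and Minsky, whether the lengths of simple curves
alone give such a test in higher genus, is not settled here.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Very few of the geodesics on a surface are simple, yet they often speak for
all the rest. Thurston proved that the supremum of the ratio of lengths of
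closed geodesics in two hyperbolic structures can be computed from simple
ones alone \cite[\S3]{Thurston}. His argument rests on a lemma about
pairs of pants. At the end of the same paper he suggested that a
three-dimensional version of the theory might tell us where quasi-Fuchsian
space stops, inside the space of all representations in $\PSL(2,\C)$.

Bowditch \cite{Bowditch} and Minsky \cite{Minsky} later raised a precise
question of this kind:
\begin{itemize}
\item If a representation takes the simple geodesics to uniform
quasigeodesics in $\hy^3$, must it be quasi-Fuchsian?
\end{itemize}
Such representations are called \df{simple-stable}. Quasi-Fuchsian space is
a component of the set of them, and the difficulty is to rule out other
components, made of indiscrete groups. For the once-punctured torus this was
recently done by Tan, Zhang and Zhang, with the help of a computer
\cite{TZZ}. The corresponding statement is false in higher rank \cite{TW}
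and already in $\hy^4$ \cite{MW}. Any positive answer must therefore use
something particular to $\hy^3$, such as the topology of the two-sphere.

We will prove a statement which holds in every genus and which comes from
that topology. Hyperbolicity along a family of geodesics can be expressed
by regions of the sphere at infinity which nest as one moves along the
geodesics (compare the multicones of \cite{ABY}). Let us ask that the
regions be disks. Cut a closed surface into pairs of pants, and suppose
that each cuff is loxodromic and has an invariant Jordan curve. Each side
of each lifted cuff is then assigned a disk. We shall prove that \emph{if
the disks nest along the simple arcs in the pants, then they nest along all
arcs, and the representation is quasi-Fuchsian}
(Theorem~\ref{main}). Every quasi-Fuchsian group passes this test, for
every pants decomposition.

The combination theorems of Klein and Maskit \cite{Maskit} also build groups
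from invariant disks, as does the method of Keen and Series \cite{KS}. In a
combination theorem the pieces are given as discrete groups, and each disk
must be disjoint from all its translates. Here there are six conditions for
each pair of pants, and discreteness is a conclusion. For a single pair of
pants we obtain a characterization of Schottky groups of rank two by three
invariant arcs (Corollary~\ref{schottky}).

This falls short of answering the question above. The regions supplied by
simple-stability need not be connected, and I do not know how to replace
them by disks. Theorem~\ref{main} shows that this replacement is exactly
what is missing.

As in Thurston's argument, the substance is in a lemma about pairs of pants.
It turns out to be a statement about homeomorphisms, a nonabelian relative
of Brouwer's translation theorem (Theorems~\ref{translations}
and~\ref{pants}). The extra generality is what makes a proof possible. Among
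homeomorphisms we can pinch the three cuffs at no cost. The graphs of the
resulting maps are three mutually tangent spheres in $S^2\times S^2$.
Gromov's theory \cite{Gromov} deforms them to three mutually tangent
M\"obius transformations, and these can only come from the thrice-punctured
sphere. It remains to see that the familiar picture of that group cannot
break down during the deformation.

\section{Elementary properties of triples}\label{elementary}

All homeomorphisms of spheres will preserve orientation. Throughout,
$\{i,j,k\}=\{1,2,3\}$, and
$$G=\langle X_1,X_2,X_3\mid X_1X_2X_3=1\rangle$$
is the fundamental group of a pair of pants. We consider actions of $G$ on a
sphere $\Sigma$, not assumed faithful. It is convenient to describe an action
by a \df{triple} $f=(f_1,f_2,f_3)$ of homeomorphisms from $\Sigma$ to a second
sphere $\Sigma'$, with
$$X_1=f_2^{-1}f_3,\qquad X_2=f_3^{-1}f_1,\qquad X_3=f_1^{-1}f_2 .$$
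Every action arises in this way, and the $f_i$ can be changed independently.

Let $A_k\subset\Sigma$ be invariant by $X_k$, for $k=1,2,3$. These sets are
\df{simply disjoint} if
$$A_i\cap A_k=\emptyset\quad\text{and}\quad A_k\cap X_iA_k=\emptyset
\qquad(i\ne k).$$
In the second condition the two choices of $i$ are equivalent. Both say that
$f_kA_k$ misses $A_k'=f_iA_k=f_jA_k$. So there are six conditions, one for
each essential simple arc in a pair of pants. The sets are
\df{totally disjoint} if, for $g\in G$, the set $A_l$ meets $gA_k$ only when
$l=k$ and $g\in\langle X_k\rangle$.

A \df{translation} is a homeomorphism of the sphere conjugate to
$\zeta\mapsto\zeta+1$.

\begin{proposition}[Translations are recognized locally]\label{local}
If $X$ has a single fixed point $x$, and its germ at $x$ is conjugate to the
germ of a translation at its fixed point, then $X$ is a translation.
\end{proposition}

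\begin{proof}
Choose a coordinate $\zeta$ on $\Sigma-\{x\}$ in which $X(\zeta)=\zeta+1$ for
$|\zeta|>R$. By Brouwer's theorem \cite{Brouwer,Franks}, every orbit of an
orientation-preserving homeomorphism of the plane without fixed points tends
to infinity in both directions. Every point, and hence every compact set, is
therefore carried into $\{\re\zeta>R\}$ by high positive powers and into
$\{\re\zeta<-R\}$ by high negative powers. The action on the plane is free
and proper, so the quotient is a cylinder.
\end{proof}

A triple is \df{parabolic} if the $X_k$ are translations with distinct fixed
points $x_k$. Write $C_k$ for the cylinder
$(\Sigma-\{x_k\})/\langle X_k\rangle$. Parabolic triples $f^n$
\df{converge} to a parabolic triple $f$ if each $f_i^n$ tends uniformly to
$f_i$ and equals $f_i$ on fixed neighborhoods of $x_j$ and $x_k$. The proof of
\ref{local} shows that for a compact set $K\subset\Sigma-\{x_k\}$, the maps
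$(X_k^n)^m$ then converge to $X_k^m$ on $K$, uniformly in $m\in\Z$.

Up to conjugacy, there is just one parabolic action by M\"obius
transformations. Indeed, normalize $X_3(z)=z+2$ and $X_1(z)=z/(cz+1)$. The
product has trace $2+2c$, so $c=-2$. We use this action of $G$ on the upper
half plane $\hy^2$ as our model. Its quotient is the thrice-punctured sphere.
Let $\Delta$ be the ideal triangle spanned by the fixed points of the $X_k$.

A parabolic triple is \df{standard} if there are $G$-equivariant embeddings
$\Phi^\pm:\hy^2\to\Sigma$, with disjoint images $\Omega^\pm$, such that for
each $k$ the two images of a small closed horodisk at the $k$th cusp project
to neighborhoods of the two ends of $C_k$. Put
$\Omega=\Omega^+\cup\Omega^-$. The M\"obius action is standard.

Here is the picture of a standard triple. The two images of $\Delta$ are
triangles with vertices $x_1,x_2,x_3$. The rest of the sphere consists of
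three closed bigons $B_k$, with $B_i\cap B_j=\{x_k\}$. The half plane beyond
the $k$th side of $\Delta$ is mapped into $B_k$ by both embeddings. The same
description applies to a triangle adjacent to $\Delta$. Transferred to
$\Sigma'$, it says that the disks
$$B_k'=f_k(\Sigma-\interior B_k)$$
satisfy $B_i'\cap B_j'=\{x_k'\}$, where $x_k'=f_ix_k=f_jx_k$.

\begin{proposition}[Continuity at cusps]\label{cusps}
The maps $\Phi^\pm$ extend continuously to each cusp of $\hy^2$, sending the
fixed point of $gX_kg^{-1}$ to $gx_k$.
\end{proposition}

\begin{proof}
Put the $k$th cusp at infinity. The images of high horodisks shrink to $x_k$,
by definition. The part of a fundamental strip for $X_k$ below a given height
lies in two truncated triangles and two half planes. Its image has compact
closure in $\Sigma-\{x_k\}$, so it is carried toward $x_k$ by high powers of
$X_k^{\pm1}$.
\end{proof}

\begin{proposition}[Standard is open]\label{open}
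If $f^n$ converges to a standard triple, then $f^n$ is standard for large $n$.
\end{proposition}

\begin{proof}
Keep the bigons $B_k$, and form the disks $B_k'$ using $f^n$. The disks $B_i'$
and $B_j'$ are unchanged near $x_k'$ and move only a little elsewhere, so they
still meet only at $x_k'$. The complement of the three disks is again a pair
of triangles.

The map $(f^n_k)^{-1}$ places these triangles in $B_k$, one along each side,
together with the disks $B_i'$ and $B_j'$, which touch $\partial B_k$ only at
its vertices. The same holds with the two spheres exchanged. By induction on
distance in the trivalent tree, the translates of the four triangles are
disjoint, except for vertices and for the common sides of neighbors. The
cyclic order of the vertices divides them into two families, each assembled
like the triangulation of $\hy^2$. This gives two equivariant continuous
injections, which are embeddings by invariance of domain. Near $x_k$, neither
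$X_k$ nor the tips of the adjacent triangles have changed, so the condition
on the ends of $C_k$ persists.
\end{proof}

\section{The first collision is simple}\label{collision}

A \df{cusp region} at $x_k$ is an open $X_k$-invariant subset of
$\Sigma-\{x_k\}$ whose image in $C_k$ is connected and contains a neighborhood
of an end. We also allow the empty set. Three cusp regions $U_k$ are
\df{admissible} if the sets $U_k\cup\{x_k\}$ are simply disjoint.

Recall that the thrice-punctured sphere has exactly six simple complete
geodesics. Their lifts starting at $x_k$, in the model, end at the
$\langle X_k\rangle$-translates of
\begin{equation}\label{four}
x_i,\qquad x_j,\qquad X_ix_k,\qquad X_i^{-1}x_k .
\end{equation}
An admissible $U_k$ contains none of the corresponding points of $\Sigma$.

\begin{proposition}[Lassos are simple]\label{lasso}
For a standard triple, admissible cusp regions lie in $\Omega$ and are
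totally disjoint.
\end{proposition}

\begin{proof}
Any point of $U_k/\langle X_k\rangle$ is the endpoint of a \df{ray}, by which
we mean an injective path in this set, parametrized by $(0,1]$, which comes
from the end. Let $\sigma$ be a lift of a ray to $\Sigma$. It starts in
$\Omega$. As long as it stays there, it has a projection $\bar\sigma$ to
$\Omega/G$, which comes from a puncture, is injective near that puncture, and
is locally injective.

Suppose $\bar\sigma$ meets itself. At the first time $t$ when it does, we have
$\sigma(t)=g\sigma(s)$ with $s<t$. The element $g$ is not in
$\langle X_k\rangle$, since the ray is injective. Going out along $\bar\sigma$
to time $t$ and returning from time $s$ traces a lasso, which is homotopic to
a simple arc. Therefore
$g\in\langle X_k\rangle X_i^{\pm1}\langle X_k\rangle$, and $U_k$ meets
$X_iU_k$. This is excluded, so $\bar\sigma$ is injective.

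Suppose next that $\sigma$ first leaves $\Omega$ at time $t$. Its earlier part
corresponds to a properly embedded line $\ell$ in $\hy^2$, which starts at the
$k$th cusp and is disjoint from its translates. The other end of $\ell$
accumulates on a connected subset of the circle. If this were more than a
point, we could choose two translates of $\ell$ starting at distinct points in
its interior, and join their initial segments by a compact arc. The line $\ell$
would cross the resulting crosscut at arbitrarily late times, and so would
meet a translate. Thus $\ell$ has a second endpoint.

The endpoints of $\ell$ are not linked with those of any translate. Either
they coincide, or they span a lift of a simple geodesic. By \ref{cusps},
$\sigma(t)$ is either $x_k$ or a translate of one of the points \eqref{four}
by a power of $X_k$. None of these is in $U_k$. Hence $U_k\subset\Omega$, and
every ray embeds in $\Omega/G$.

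Finally, suppose $y\in U_k$ and $gy\in U_l$. If $l=k$ and the two points agree
in $C_k$, then $g\in\langle X_k\rangle$, because $G$ acts freely on $\Omega$.
Otherwise choose rays to the two points, disjoint in $C_k$ if $l=k$. Their
images in $\Omega/G$ meet. Follow one until it first meets the other, and
return along the other. This is a simple arc between punctures. If it is
inessential, the rays meet in $C_k$. If it is essential, one of the six
conditions fails. Both are contradictions.
\end{proof}

Since an overlap of open sets survives a small perturbation, the conclusion
passes to limits.

\begin{corollary}[Disjointness in the limit]\label{limit}
Suppose a parabolic triple is a limit of standard triples.
\begin{itemize}
\item[(a)] Admissible cusp regions are totally disjoint.
\item[(b)] Let $U$ and $U'$ be cusp regions at opposite ends of $C_3$, each
admissible when accompanied by two empty regions. Then every translate of $U$
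misses $U'$.
\end{itemize}
\end{corollary}

\begin{proof}
Suppose there is a forbidden overlap. Replace each region by the union of a
small horodisk and the $\langle X_k\rangle$-orbit of a connected open set $K$
which meets the horodisk and has compact closure in the region. We can do
this so as to retain the overlap. Now the \emph{closures} of the regions
satisfy the required disjointness conditions.

Form the same unions with $X_k^n$ in place of $X_k$. They are cusp regions for
$f^n$. For large $n$ they are admissible, by uniform convergence, and they
still overlap. In case (a) this contradicts \ref{lasso}. In case (b),
\ref{lasso} puts one of the two regions in $\Omega^+$ and the other in
$\Omega^-$, which is again a contradiction.
\end{proof}

\section{Limits of standard triples}\label{limits}

We have no control over the shape of the triangles for a sequence of standard
triples. Instead of trying to take their limit, we will make new ones, by
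inflating a horodisk until it touches a translate. The device is borrowed
from the usual construction of Brouwer's translation arcs.

Call a parabolic triple \df{smooth} if both spheres are the Riemann sphere,
the $f_i$ are diffeomorphisms, and each $X_k$ agrees near $x_k$ with a
parabolic M\"obius transformation.

\begin{proposition}[Standard is closed]\label{closed}
A smooth triple which is a limit of standard triples is standard.
\end{proposition}

\begin{proof}
Write $T=X_3$ and $h=X_1$, so that $Th=X_2^{-1}$. Identify $C_3$ smoothly with
$S^1\times\R$, and let $H_s\subset\Sigma$ be the preimage of
$S^1\times(s,\infty)$. It is disjoint from $hH_s$ for large $s$, but not for
all $s$. Let $H$ be the largest $H_s$ which is disjoint from its image.

At each point of its closure, $H$ contains small sectors of every angle less
than $\pi$. This includes the point $x_3$, where $H$ contains a round
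horodisk. A sector of angle near $\pi$ at the fixed point of a parabolic
M\"obius transformation meets its image. As $H$ misses both $X_1H$ and
$X_2H=h^{-1}H$, its closure omits $x_1$ and $x_2$. Also $H$ omits
$h^{\pm1}x_3$, which lies in the closure of $h^{\pm1}H$. So $H$ is admissible.

Construct $H'$ in the same way from the other end. By \ref{limit}, all the
sets $gH$ and $gH'$, for $g\in G/\langle T\rangle$, are disjoint. The property
of containing wide sectors is preserved by diffeomorphisms. Hence
\begin{equation}\label{three}
\text{no point lies in the closures of three of these sets.}
\end{equation}
In particular $h^{\pm1}x_3\notin\overline H$. By the maximality of $H$, the
closures of $H$ and $hH$ meet. There is therefore a point $z$ such that both
$z$ and $w=hz$ lie on the line $\partial H-\{x_3\}$.

We call the translates of $z$ \df{contacts}. By \eqref{three}, the stabilizer
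of $z$ preserves the pair of cosets $\langle T\rangle$,
$h^{-1}\langle T\rangle$. Since $G$ is free on $T$ and $h$, this stabilizer is
trivial. Points of $H$ also have trivial stabilizer. The translates of $H$,
joined at the contacts, form the pattern of a tree, namely the Bass--Serre
tree with vertex set $G/\langle T\rangle$.

\medskip
Next we locate $w$. Regard $\overline H-\{x_3\}$ as a closed half plane on
which $T$ acts by a unit translation, and let $c_1$ be the semicircle joining
$z$ to $w$. The arcs $h^mc_1$, together with $x_1$, form a Jordan curve $L_1$.
The curves $L_1$ and $TL_1$ can meet only in $c_1\cap Tc_1$: apart from $H$,
they run through different translates of $H$ and different contacts, and
$Tx_1\ne x_1$. Two Jordan curves cannot meet in a single crossing, so $c_1$
does not cross $Tc_1$. This means that $w$ is between $T^{-1}z$ and $Tz$.

The same argument applies to $Th$ and the semicircle $c_2$ from $z$ to $Tw$,
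which generate a Jordan curve $L_2$ through $x_2$. So $Tw$ is also between
$T^{-1}z$ and $Tz$. The order along the line must be
$$\dots,\ T^{-1}z,\ w,\ z,\ Tw,\ Tz,\ \dots$$
The $\langle T\rangle$-translates of $c_1$ and $c_2$ thus form a scalloped
line, which cuts off a smaller open half plane $E_3\subset H$.

For $l=1,2$, let $E_l$ be the component of $\Sigma-L_l$ which does not contain
$E_3$. The map $X_l$ preserves the orientation of $L_l$, so it preserves
$E_l$, and all the $X_l^mE_3$ lie outside $E_l$. Any other translate of $E_3$
is joined to one of these by a chain of translates and contacts which avoids
$L_l$. Hence $E_l$ misses every translate of $E_3$. Being open, it also misses
every translate of $L_1$ and $L_2$. It follows that any two translates of
$E_1$ or $E_2$ are disjoint, unless they have the same boundary.

Four regions meet around $z$, in the order $E_3$, $E_1$, $h^{-1}E_3$, $E_2$.
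The translates of the three regions, of the two arcs and of $z$ thus make up
a surface which is mapped injectively and continuously onto a subset
$\Omega^+$ of $\Sigma$. The arcs form the Cayley tree of $G$ for the basis
$h,Th$, and the quotient consists of three punctured disks attached to a
figure eight. The model has an identical decomposition, so we obtain an
equivariant embedding $\Phi^+$. Each $E_k$ projects to a half cylinder in
$C_k$.

\medskip
Starting from $H'$, we get regions $E_k'$ and an embedding $\Phi^-$ in the
same way. The translates of $E_3'$ and their contacts form a connected set.
By \eqref{three} and the triviality of stabilizers, it misses $L_1$ and $L_2$.
It accumulates at $x_3$, which lies outside $\overline E_1$ and
$\overline E_2$. Thus it misses $E_1$ and $E_2$, and so does its closure.
The same holds with the two families exchanged. Consequently $\Omega^+$ and
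$\Omega^-$ are disjoint. In particular $E_k$ and $E_k'$ occupy opposite ends
of $C_k$, and the triple is standard.
\end{proof}

\section{Pseudoholomorphic graphs}\label{graphs}

We now need a way to move an arbitrary smooth triple to the M\"obius triple
without creating fixed points. The fixed points of $X_k$ are the
intersections of the graphs of $f_i$ and $f_j$ in $M=\Sigma\times\Sigma'$.
If the graphs are kept pseudoholomorphic, new intersections cannot appear,
because there are no negative ones to cancel them.

Call an almost complex structure $J$ on $M$ \df{split} if it preserves the
tangent planes to the two factors, is the standard structure on the first,
and gives the standard orientation to the second. Its restriction to the
second factor may depend on both coordinates. It is described by a Beltrami
coefficient $\mu(z,w)$ with $|\mu|<1$. Every split structure is compatible
with the product symplectic form, and makes the horizontal and vertical
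spheres holomorphic.

We use three facts from Gromov's theory \cite{Gromov,MS}, valid for any
smooth compatible $J$ on $M$.
\begin{itemize}
\item Distinct irreducible $J$-curves meet in isolated points with positive
multiplicities. The multiplicity is one exactly at a transverse intersection
of smooth points.
\item Through any three points there is a stable $J$-curve of genus zero in
the class of the diagonal. (The Gromov--Witten invariant is $1$.)
\item If $J_n\to J$, then $J_n$-spheres in this class have a subsequence
converging to a stable $J$-curve, smoothly away from the nodes.
\end{itemize}

Suppose $J$ is split. By the first fact, applied to the horizontal and
vertical spheres, a stable curve in the diagonal class is of one of two
kinds. It is either a \df{graph} of an orientation-preserving
diffeomorphism, or a \df{cross}, the union of a horizontal and a vertical
sphere. Two distinct graphs meet twice, counting multiplicity. In particular,
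three points whose first coordinates are distinct and whose second
coordinates are distinct lie on a unique graph. It depends continuously, in
the $C^\infty$ topology, on the points and on $J$.

Let $\Gamma$ be a graph and $p\in\Gamma$. The \df{pencil} of $(\Gamma,p)$
consists of $\Gamma$, the other graphs tangent to $\Gamma$ at $p$, and the
cross with node $p$.

\begin{lemma}[Pencils fill]\label{pencil}
Each point $q\ne p$ lies on exactly one member of the pencil. This member
depends continuously on $(J,\Gamma,q)$.
\end{lemma}

\begin{proof}
Two distinct members use up their intersection number at $p$, which gives
uniqueness.

Consider a sequence of graphs, each having both of its intersections with
$\Gamma$ (or with a graph converging to $\Gamma$) at points tending to $p$.
Suppose it converges to a cross whose node is not $p$. One branch of the cross
contains $p$. The other meets $\Gamma$ transversely at a point $r\ne p$. This
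is not the node, since the first branch meets $\Gamma$ only once. The
intersection at $r$ persists and gives a third intersection, which is
impossible. Thus every limit of such a sequence belongs to the pencil.

For existence, we may suppose $q$ is neither on $\Gamma$ nor on the cross.
Apply the observation to the graphs through $p$, $q$ and $p_n$, where
$p_n\to p$ along $\Gamma$. Continuity follows from the same observation and
uniqueness.
\end{proof}

\begin{lemma}[The third graph]\label{third}
Let $\Gamma_1$ and $\Gamma_2$ be distinct graphs, tangent at $p_3$, and let
$p_2$ be another point of $\Gamma_1$. There is exactly one graph
$\Gamma_3\ne\Gamma_1$ which is tangent to $\Gamma_1$ at $p_2$ and tangent to
$\Gamma_2$ somewhere. It depends continuously on $(J,\Gamma_1,\Gamma_2)$.
\end{lemma}

\begin{proof}
Since $p_2\notin\Gamma_2$, each $q\in\Gamma_2$ lies on one member of the pencil
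of $(\Gamma_1,p_2)$. Let $\iota(q)$ be the other intersection of this member
with $\Gamma_2$, counted with multiplicity. Then $\iota$ is a continuous
involution of $\Gamma_2$, whose fixed points are the tangencies. It fixes
$p_3$, and it exchanges the two points on the cross.

We claim that $\iota$ preserves orientation. Choose $q\ne\iota(q)$ whose
member is the graph of a map $u$, and write $\Gamma_2$ as the graph of $v$.
Let $q'$ run around a small loop about $q$ in $\Gamma_2$, and let $u'$ be the
map whose graph is the member through $q'$. For any $z$ other than the first
coordinate of $p_2$, the point $u'(z)$ runs around a small loop which avoids
$u(z)$. Its winding number is independent of $z$. If $z$ and $z'$ are the
first coordinates of $q$ and $q'$, then
$$u'(z)-u(z)=(dv-du)(z'-z)+o(|z'-z|).$$
The map $dv-du$ is nonzero and complex linear for $J$, so it preserves
orientation. The winding number is therefore that of $q'$ about $q$. For the
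same reason it is that of $\iota(q')$ about $\iota(q)$. This proves the claim.

An orientation-preserving involution of the sphere, other than the identity,
is conjugate to a half turn \cite{CK}. So $\iota$ has exactly one fixed point
besides $p_3$, and the member through it is $\Gamma_3$. This fixed point has
index one, so it persists under perturbation. By uniqueness it moves
continuously, and by \ref{pencil} so does $\Gamma_3$.
\end{proof}

\begin{theorem}[Smooth triples are standard]\label{smooth}
Every smooth parabolic triple is standard.
\end{theorem}

\begin{proof}
The graphs of the $f_i$ meet only at the three points $p_k=(x_k,x_k')$. To
make the graph of $f_i$ holomorphic, we must prescribe $\mu$ along it, by
pushing forward the standard structure with $f_i$. Near $x_k'$, the
push-forwards by $f_i$ and $f_j$ agree, since $X_k$ is holomorphic near $x_k$.
Use this common structure near $p_k$, and extend $\mu$ to $M$ by a partition
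of unity. Let $J_t$ be the split structure with coefficient $(1-t)\mu$.

Choose a third point on the graph of $f_1$, and let $\Gamma_1^t$ be the
$J_t$-graph through this point, $p_2$ and $p_3$. Choose a continuous path $q_t$
which starts on the graph of $f_2$, and avoids $\Gamma_1^t$ and the cross at
$p_3$. Let $\Gamma_2^t$ be the member through $q_t$ of the pencil of
$(\Gamma_1^t,p_3)$. Let $\Gamma_3^t$ be given by \ref{third}. We obtain a path
of triples $f^t$ of diffeomorphisms. By uniqueness $f^0=f$, and $f^1$ consists
of M\"obius transformations. Each $X_k^t$ has a single fixed point. The three
fixed points are distinct, because any two of the three tangencies are
distinct points of one graph.

It remains to tidy up the path near the fixed points. Take a M\"obius
coordinate $z$ centered at the fixed point of $X=X_k^t$. Since both graphs are
$J_t$-holomorphic, $|\partial X/\partial\bar z|\le C|X(z)-z|$. The leading term
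of $X(z)-z$ is therefore a holomorphic monomial, whose degree is the
intersection multiplicity. Thus
$$X(z)=z+\kappa z^2+O(|z|^3),\qquad \kappa\ne0,$$
uniformly in $t$. Let $P(z)=z/(1-\kappa z)$, and let $\chi$ be a cutoff
function which is $0$ near the origin and $1$ outside the unit disk. Replace
$X$ near the origin by $P+\chi(z/\delta)(X-P)$, by changing one of its two
factors $f_i^t$, $f_j^t$ there. For small $\delta$ this is a $C^1$-small change
which retains the displayed estimate. It creates no fixed points for any of
the three maps, and it does nothing when $t=0$ or $1$. By \ref{local}, the
triples are now parabolic and smooth.

Finally, change coordinates by continuous families of diffeomorphisms
$\alpha_t$ of $\Sigma$ and $\beta_t$ of $\Sigma'$, starting at the identity.
Near the $k$th fixed point, take $\alpha_t$ to be a M\"obius conjugacy from the
germ of $X_k^t$ to that of $X_k^0$. Near its image, take
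$\beta_t=f_i^0\alpha_t(f_i^t)^{-1}$. Such families exist by isotopy extension.
The maps $\beta_tf_i^t\alpha_t^{-1}$ are independent of $t$ near $x_j$ and
$x_k$, so the path is continuous in the sense of \S\ref{elementary}.

By \ref{open} and \ref{closed}, the set of $t$ for which the triple is standard
is open and closed. It contains $1$, so it contains $0$.
\end{proof}

\section{Pairs of pants acting on the sphere}\label{actions}

\begin{theorem}[Three translations]\label{translations}
Let $X_1,X_2,X_3$ be homeomorphisms of the sphere with $X_1X_2X_3=1$, each
conjugate to a translation, and with distinct fixed points. Then admissible
cusp regions are totally disjoint. In particular, the group they generate is
free on $X_1$ and $X_2$, and acts properly discontinuously on a nonempty open
set.
\end{theorem}

\begin{proof}
Using the Schoenflies theorem, identify $\Sigma$ with the Riemann sphere so that
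each $X_k$ is M\"obius near $x_k$. The points $x_k'$ are distinct, so we can
identify $\Sigma'$ with the Riemann sphere so that $f_i$ and $f_j$ are local
diffeomorphisms near $x_k$. Each $f_i$ is a uniform limit of diffeomorphisms
which agree with it on fixed neighborhoods of $x_j$ and $x_k$. Good enough
approximations have no new coincidences, so by \ref{local} they form smooth
parabolic triples. Apply \ref{smooth} and \ref{limit}. For the last assertion,
note that three sufficiently small horodisks are admissible.
\end{proof}

The number three is essential. Four parabolic M\"obius transformations with
product the identity can generate an indiscrete group.

By a \df{disk} we now mean the closure of a Jordan domain. Note that every
loxodromic M\"obius transformation is topologically conjugate to
$\zeta\mapsto2\zeta$.

\begin{theorem}[Six arcs suffice]\label{pants}
Suppose $G$ acts on the sphere, and each $X_k$ is conjugate to
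$\zeta\mapsto\zeta+1$ or to $\zeta\mapsto2\zeta$. Let $D_k$ be a disk invariant
by $X_k$. If the three disks are simply disjoint, then their interiors are
totally disjoint.
\end{theorem}

\begin{proof}
The fixed points of $X_k$ lie on $\partial D_k$. If there are two, let $I_k$ be
one of the two invariant closed arcs of $\partial D_k$ joining them. If there is
one, let $I_k$ be that point. The action of $X_k$ on the plane $\Sigma-I_k$ is
free and proper, so $X_k$ becomes a translation when $I_k$ is collapsed to a
point, and $U_k=\interior D_k$ becomes a cusp region.

Collapse the three sets $I_k$ in $\Sigma$, and the three sets
$I_k'=f_iI_k=f_jI_k$ in $\Sigma'$. The quotients are spheres. The map $f_k$
descends to a local homeomorphism, except at $I_k$ and at $f_k^{-1}I_k'$. By
hypothesis these two sets are disjoint from each other and from $D_i$ and
$D_j$, and the second is disjoint from $D_k$. Enclose them in small disks $N_k$
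and $M_k$. These disks and their images by $f_k$ remain disks after the
collapse. Define a homeomorphism $\hat f_k$ of the quotient spheres by using
$f_k$ outside $N_k$ and $M_k$, and extending in any way inside.

No coincidences are created. Indeed, $\hat f_i$ and $\hat f_j$ are unaltered
near $I_k$, and take a neighborhood of $I_k$ onto a neighborhood of $I_k'$. They
therefore take $N_k$ near to $I_k'$ and $M_k$ away from it, while $\hat f_k$
does the opposite. By \ref{local}, $\hat f$ is a parabolic triple, with fixed
points $x_k=[I_k]$.

The maps $f_i$ and $f_j$ are unaltered on $U_k$, so $U_k$ is still a cusp
region. The three regions are admissible, because
$\hat f_k(U_k\cup\{x_k\})\subset f_k(D_k\cup N_k)$, and this misses $D_k'$. By
\ref{translations} they are totally disjoint for $\hat f$, however small we
chose $N_k$ and $M_k$.

Suppose $gU_k$ meets $U_l$ in the original action. Write $g$ as a word in the
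$f_i^{\pm1}$. Arcs are nowhere dense, so there is a point $y\in U_k$ with
$gy\in U_l$ whose successive images along this word avoid all the collapsed
sets. If $N_k$ and $M_k$ are small enough for each $k$, the same word in the
$\hat f_i^{\pm1}$ has the same effect on $y$. Hence $l=k$ and
$g\in\langle X_k\rangle$.
\end{proof}

\section{Simple arcs detect quasi-Fuchsian groups}\label{final}

Let $S$ be a closed oriented surface of genus at least two, with a pants
decomposition. A \df{wall} is a lift of a cuff to the universal cover,
together with a transverse orientation. Write $\bar\gamma$ for the wall
$\gamma$ with the opposite orientation. Say that $\gamma_2$ \df{follows}
$\gamma_1$ if they lie on distinct boundary lines of one lifted pair of pants,
with $\gamma_1$ pointing in and $\gamma_2$ pointing out. It \df{follows simply}
if the arc between them projects to the homotopy class of a simple arc.

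\begin{theorem}[Nesting along simple arcs]\label{main}
A representation $\rho:\pi_1(S)\to\PSL(2,\C)$ is quasi-Fuchsian if and only if
the cuffs are loxodromic and there is a $\rho$-equivariant assignment of a disk
$D(\gamma)$ to each wall, such that
\begin{itemize}
\item[(a)] $D(\bar\gamma)$ is the closure of the complement of $D(\gamma)$, and
\item[(b)] $D(\gamma_2)\subset\interior D(\gamma_1)$ whenever $\gamma_2$ follows
$\gamma_1$ simply.
\end{itemize}
\end{theorem}

For a surface of genus $g$, the data consist of $3g-3$ Jordan curves, and (b)
consists of $12g-12$ conditions.

We will use Sullivan's stability theorem \cite[Theorem A]{Sullivan}: if a
finitely generated, torsion-free, nonsolvable subgroup of $\PSL(2,\C)$ is not
locally rigid, and all representations near the inclusion are faithful, then
the subgroup is discrete and convex cocompact.

\begin{proof}
For a Fuchsian group, take the round disks bounded by the circles which contain
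the axes of the cuffs. A quasi-Fuchsian group is conjugate to a Fuchsian group
by a homeomorphism of the sphere, so it also has such disks.

Conversely, suppose the disks are given. Consider a lifted pair of pants, and
the disks assigned to its outward-pointing walls. They are the translates of
three disks $D_k$ by the pants group. By (a), condition (b) says exactly that
the $D_k$ are simply disjoint. By \ref{pants}, all the outward disks have
disjoint interiors. Therefore
$$D(\gamma_2)\subset D(\gamma_1)\qquad
\text{whenever $\gamma_2$ follows $\gamma_1$.}$$
The inclusion is proper, since $D(\gamma_1)$ contains other outward disks as
well. By induction, the disks decrease strictly along any sequence of walls
crossed by a geodesic.

Let $g\ne1$ be an element of $\pi_1(S)$. Choose a lift of a cuff which is not
preserved by $g$, and orient it toward its image to get a wall $\gamma$. One of
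the two disks $D(g\gamma)$, $D(g\bar\gamma)$ is then properly contained in
$D(\gamma)$. This is impossible if $\rho(g)=1$. So $\rho$ is faithful.

The hypothesis is open. If $\rho'$ is near $\rho$, then the image by $\rho'$ of
each cuff is conjugate to its image by $\rho$, through a homeomorphism uniformly
near the identity. (Up to M\"obius transformations near the identity, it has the
form $z\mapsto z|z|^\epsilon$ with $\epsilon\in\C$ small.) Move one Jordan curve
for each cuff by these homeomorphisms, and extend equivariantly. Up to the
group action, (b) consists of finitely many conditions that compact sets be
disjoint, so it persists.

Thus all representations near $\rho$ are faithful. A faithful representation of
$\pi_1(S)$ is not locally rigid, since it can be twisted along a cuff. By
Sullivan's theorem $\rho$ is convex cocompact, that is, quasi-Fuchsian.
\end{proof}

For one pair of pants, arcs can take the place of disks.

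\begin{corollary}[Three arcs detect Schottky groups]\label{schottky}
Let $X_1,X_2,X_3\in\PSL(2,\C)$ be loxodromic, with $X_1X_2X_3=1$. Then $X_1$ and
$X_2$ freely generate a Schottky group if and only if there are simply disjoint
arcs $I_k$, where $I_k$ is invariant by $X_k$ and joins its two fixed points.
\end{corollary}

\begin{proof}
Given the arcs, note that each projects to a simple closed curve in the quotient
torus of $X_k$. Thin annuli about these curves lift to invariant disks, which
are still simply disjoint. By \ref{pants} the representation of $G$ is faithful.
The hypothesis is open, as above, so the group is convex cocompact by Sullivan's
theorem. A free convex cocompact group is a Schottky group \cite{Maskit}.

Conversely, every free basis of a Schottky group is a set of Schottky generators
\cite{Chuckrow}. So the marked group is topologically conjugate to the Fuchsian
group of a pair of pants. For that group, take the closed intervals of the
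circle which are cut off by the axes of the three boundary curves.
\end{proof}

The arcs which return to the cuff they started from cannot be left out of the
test. Take two hyperbolic isometries of $\hy^2$ whose axes have disjoint
closures, and which move in the same direction. The axis of their product lies
between the two, so the three axes are disjoint invariant arcs. But if the
translation lengths are small, the Margulis lemma shows that the group is not
discrete.

The proof of \ref{main} gives a certificate with a margin. The smallest of the
$12g-12$ gaps in (b) controls how far the generators can be moved while the
group is guaranteed to remain quasi-Fuchsian. It would be good to know how to
find the Jordan curves from the lengths of simple geodesics. By \ref{main}, a
construction which succeeds for every simple-stable representation would answer
Minsky's question in every genus, and a positive answer would imply that the
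curves always exist.

\end{document}
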